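\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\opt}{\mathrm{OPT}}

\title{On the Competitive Ratio of the Greedy \\ Algorithm for Online Steiner Forest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the \emph{online Steiner forest problem}, $k$ pairs of vertices of a weighted graph are revealed one at a time, and each pair must be connected on arrival by buying edges.
The \emph{greedy algorithm} buys a cheapest connecting path, the edges it already owns being free.
We show that its competitive ratio is $\Theta(\log k\log\log k)$.
The upper bound improves the $O(\log^2 k)$ bound proved by Awerbuch, Azar, and Bartal in 1996.
It comes from a walk-counting game that we adapt from the study of good edge-labellings.
The matching lower bound is a random construction, and it disproves the conjecture that the ratio is $O(\log k)$.
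\end{abstract}

\section{Introduction}

Let $G$ be a finite connected graph with positive edge weights $w$.
A \emph{request} is a pair of vertices, called its \emph{terminals}.
Requests $(s_1,t_1),\dots,(s_k,t_k)$ arrive in this order, and each must be connected by bought edges before the next is revealed.
The \emph{greedy algorithm} serves $(s_i,t_i)$ by buying a shortest $s_i$--$t_i$ path, where previously bought edges have weight zero and ties are broken arbitrarily.
We write $\opt$ for the least weight of a subgraph connecting every requested pair.
All logarithms are to base $2$.

Let $f(k)$ be the competitive ratio of the greedy algorithm, that is, the supremum of its cost divided by $\opt$ over all runs with $k$ requests and $\opt>0$.
Imase and Waxman~\cite{IW} showed that the ratio is $\Theta(\log k)$ when all requests share a terminal, so that
$$
f(k)=\Omega(\log k)\:.
$$
Awerbuch, Azar, and Bartal~\cite{AAB} proved that
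$$
f(k)=O(\log^2 k)\:,
$$
and conjectured that $f(k)=O(\log k)$.
Berman and Coulston~\cite{BC} attained the ratio $O(\log k)$ with a different algorithm, which buys additional edges.
The closest work to ours is that of Bamas, Drygala, and Maggiori~\cite{BDM}.
They gave the bound $O(\log k\log\log k)\,\opt$ for the total cost of those requests whose cost is within a polylogarithmic factor of the original distance between their terminals.
For a variant of the algorithm they obtained the same bound in further cases, for instance when the successive costs are nonincreasing.
To our knowledge, neither of the two displayed bounds has been improved for general instances.

We determine the order of $f(k)$.

\begin{theorem}\label{thm:main}
For all sufficiently large $k$,
$$
\frac{1}{300}\,\log k\,\log\log k\;\le\; f(k)\;\le\;140\,\log k\,\log\log k\:.
$$
\end{theorem}

In particular, the conjecture of~\cite{AAB} is false, and the greedy algorithm is worse than the best online algorithm by a factor of order exactly $\log\log k$.
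In our lower bound instances every request is served at the original distance between its terminals, so the bound of~\cite{BDM} for such requests is tight as well.

The upper bound uses an idea of Mehrabian, Mitsche, and Pra\l{}at~\cite{MMP}.
They bounded the density of graphs with a good edge-labelling by counting nondecreasing walks through a game, in which each edge replaces the numbers at its two ends by their sum.
Every move forces the numbers to grow, while uniqueness of walks keeps them small.
We play a damped form of this game on an Euler tour of the optimal solution, with volumes of balls as the starting numbers.
Three other ingredients have precedents.
Walks that alternate between a spanning cycle and its chords are used by Bodwin~\cite{Bodwin} for light spanners.
Walks are counted with the inequality of arithmetic and geometric means by Alon, Hoory, and Linial~\cite{AHL}.
Logarithms of ratios of ball volumes are telescoped over scales by Fakcharoenphol, Rao, and Talwar~\cite{FRT}.

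\section{The Proofs}

We treat the two inequalities of Theorem~\ref{thm:main} separately. Neither proof relies on an outside result.

\subsection{The upper bound}

Fix a run of the algorithm.
Let $P_i$ be the path chosen for the $i$th request, and let $B_i$ be the set of edges of $P_1,\dots,P_i$, with $B_0=\emptyset$.
We regard each edge as a segment whose length is its weight, so we can speak of points inside edges.
Let $d_i$ be the shortest-path pseudometric obtained by giving length zero to the edges of $B_i$.
Put $d=d_0$, and note that $d_0\ge d_1\ge\dots\ge d_k$.
The cost of the $i$th request is $c_i=d_{i-1}(s_i,t_i)$, and the total cost is
$$
W=c_1+\dots+c_k=w(B_k)\:.
$$
By a \emph{component of $B_i$} we mean a component of the graph $(V(G),B_i)$.

For $r,D>0$, an \emph{$(r,D)$-link at time $i$} is a pair $\{x,y\}$ with
$$
d(x,y)\le D\:,\qquad d_{i-1}(x,y)\ge r/2\:,\qquad d_i(x,y)=0\:.
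$$
The terminals of a request may be very far apart in $G$ compared with its cost, because its path may run along edges bought earlier.
The first lemma shows that most requests nevertheless create a link between two terminals that are close in $G$.

\begin{lemma}\label{lem:links}
Let $r,\Lambda>0$, and let $I$ be a set of indices with $c_i\ge r$ for all $i\in I$.
For all but at most $3W/\Lambda$ indices $i\in I$, there is an $(r,2\Lambda)$-link at time $i$ whose two ends are terminals of requests in $I$.
\end{lemma}

\begin{proof}
Call a component \emph{large} if its total weight is at least $\Lambda$, and \emph{small} otherwise.
Let $K_i$ be the component of $B_i$ containing $P_i$.
It is the union of $P_i$ and the components of $B_{i-1}$ that $P_i$ meets.
Let $q_i$ be the number of large components among the latter.
There are three cases.

\begin{description}
\item[$K_i$ is small.]
Then $d(s_i,t_i)<\Lambda$, so for $i\in I$ the pair $\{s_i,t_i\}$ is a link of the required kind.

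\item[$K_i$ is large and $q_i\ne1$.]
We count these indices among all of $1,\dots,k$.
If $q_i=0$, then the edges of $K_i$ lie in a large component for the first time at step $i$.
The graphs $K_i$ arising in this way are therefore edge-disjoint, and there are at most $W/\Lambda$ of them.
Only these steps increase the number of large components, each by one.
Every step with $q_i\ge2$ decreases that number, so there are at most $W/\Lambda$ such steps too.

\item[$q_i=1$.]
Let $i\in I$, and let $A_i$ be the large component of $B_{i-1}$ met by $P_i$.
All points of $A_i$ are at $d_{i-1}$-distance zero from one another, and $d_{i-1}(s_i,t_i)\ge r$.
Hence we can choose $x_i\in\{s_i,t_i\}$ at $d_{i-1}$-distance at least $r/2$ from every point of $A_i$.
Suppose that some earlier index $j\in I$ with $q_j=1$ satisfies $x_j\in A_i$ and $d(x_i,x_j)\le2\Lambda$.
Then $\{x_i,x_j\}$ is a link of the required kind.
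If there is no such $j$, call $i$ \emph{isolated}.

For isolated $i$, let $N_i$ be the set of points that can be reached from $x_i$ by a path of length at most $\Lambda$ inside $K_i$.
Either $N_i=K_i$, or $N_i$ contains a path of length $\Lambda$.
In both cases its total length is at least $\Lambda$.

Suppose that $N_j$ meets $N_i$ for two isolated indices $j<i$.
Then $d(x_i,x_j)\le2\Lambda$ and $K_j\subseteq K_i$.
The component of $B_{i-1}$ containing $K_j$ is large and lies in $K_i$, so it is $A_i$.
Thus $x_j\in A_i$, contrary to $i$ being isolated.
The sets $N_i$ are therefore disjoint, and at most $W/\Lambda$ indices are isolated.
\end{description}
Altogether at most $3W/\Lambda$ indices of $I$ are left without a link.
\end{proof}

We count links by a game.
Let $X$ be a set of $n\ge2$ \emph{positions}, each located at a point of $G$, where different positions may have the same location.
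Let $\sigma$ be a permutation of $X$ such that $d(x,\sigma(x))\le1$ for every $x$.
We call the cycles of $\sigma$ \emph{tours}, and we put
$$
V_x(\rho)=\bigl|\{z\in X: d(x,z)\le\rho\}\bigr|\:.
$$
Each position taking part in the game holds a positive number.
A \emph{move} along a link replaces the numbers $a$ and $b$ at its ends by
$$
a+\frac b2\qquad\text{and}\qquad b+\frac a2\:.
$$
A \emph{round} consists of one move along each link, in order of time, after which every number is passed from its position $x$ to $\sigma(x)$.
In the game of~\cite{MMP} both numbers become $a+b$.
The factor $1/2$ serves to discount walks that use many links, since such walks can travel far in $G$.
The game yields the following bound.

\begin{theorem}\label{thm:game}
Let $r$ be a positive multiple of $8$, and let $D\ge r$.
Suppose that we are given $m$ $(r,D)$-links at distinct times, and that their ends are positions lying on tours with at least $r$ positions.
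Then
$$
mr\;\le\;8\sum_{x\in X}\log\frac{2\,V_x\bigl(D\lceil\log n\rceil\bigr)}{V_x(r/16)}\:.
$$
\end{theorem}

We first deduce the upper bound, and return to Theorem~\ref{thm:game} afterwards.

\begin{proof}[Proof of the upper bound of Theorem~\ref{thm:main}]
Rescale the weights so that $\opt=16k$, and let $F$ be an optimal forest without isolated vertices.
For each tree of $F$, take a closed walk that traverses each of its edges twice, and mark one visit to each terminal in the tree.
The marks cut these walks into at most $2k$ stretches, of total length $32k$.
Divide each stretch of length $\ell$ into $\lceil\ell\rceil$ equal parts.
Let $X$ consist of the marks and the division points, and let $\sigma$ send each of them to the next one on its closed walk.
Then $d(x,\sigma(x))\le1$ for all $x$, and
$$
32k\le n\le34k\:.
$$
We identify each terminal in $F$ with its mark.
If $c_i>0$, then $s_i$ and $t_i$ lie on a common tour, which has at least $d(s_i,t_i)\ge c_i$ positions.

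The requests with $c_i<8$ cost at most $8k$ in total.
Since $c_i\le\opt$, every other request belongs to one of the sets
$$
I_j=\{i: 2^j\le c_i<2^{j+1}\}\:,\qquad 3\le j\le\lfloor\log(16k)\rfloor\:.
$$
The number of these sets is $S=\lfloor\log k\rfloor+2$.
Apply Lemma~\ref{lem:links} to $I_j$ with $r=2^j$ and $\Lambda=12S\,2^j$.
We obtain $m_j$ links at distinct times, where $|I_j|\le m_j+W/(4S\,2^j)$.
Hence
$$
W\;\le\;8k+\sum_j2^{j+1}|I_j|\;\le\;8k+2\sum_j2^jm_j+\frac W2\:,
$$
and so
\begin{equation}\label{eq:W}
W\le16k+4\sum_j2^jm_j\:.
\end{equation}

The ends of these $m_j$ links are terminals of requests in $I_j$, so they lie on tours with at least $2^j$ positions.
Thus Theorem~\ref{thm:game} applies with $r=2^j$ and $D=24S\,2^j$.
Put
$$
g=\Bigl\lceil\log\bigl(384\,S\lceil\log n\rceil\bigr)\Bigr\rceil
\qquad\text{and}\qquad
\phi_x(j)=\log V_x(2^{j-4})\:.
$$
Then $D\lceil\log n\rceil\le2^{j+g-4}$, and therefore
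$$
2^jm_j\le8\sum_{x\in X}\bigl(1+\phi_x(j+g)-\phi_x(j)\bigr)\:.
$$
Each function $\phi_x$ is nondecreasing and takes values in $[0,\log n]$.
Consequently,
$$
\sum_j\bigl(\phi_x(j+g)-\phi_x(j)\bigr)
=\sum_{u=0}^{g-1}\sum_j\bigl(\phi_x(j+u+1)-\phi_x(j+u)\bigr)\le g\log n\:.
$$
Substituting into~\eqref{eq:W} gives $W\le16k+32n(S+g\log n)$.
Finally, $g=(2+o(1))\log\log k$, so
$$
\frac W{\opt}\le1+68\bigl(S+g\log(34k)\bigr)=(136+o(1))\log k\log\log k\:.\qedhere
$$
\end{proof}

It remains to prove Theorem~\ref{thm:game}.
Let $Y$ be the set of positions on tours with at least $r$ positions.
Let $H$ be the multigraph on $Y$ whose edges are the $m$ given links together with one \emph{arc} $x\sigma(x)$ for each $x\in Y$.
The ends of a link are distinct, so $H$ has no loops.

A \emph{block} is a walk in $H$ that follows zero or more links, in strictly increasing order of time, and then follows one arc forwards, from some $x$ to $\sigma(x)$.
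A \emph{nice $t$-walk} is a walk formed by $t$ consecutive blocks.
We put $T=r/8$.
Two lemmas show that different nice $T$-walks with the same last position must start far apart.

\begin{lemma}\label{lem:trail}
Suppose that a walk in $H$ from $x$ to $x'$ repeats no edge, and contains $\ell$ arcs and at least one link.
Then $\ell+d(x,x')\ge r/2$.
\end{lemma}

\begin{proof}
Let $\{u,v\}$ be the latest link of the walk, traversed from $u$ to $v$, and let $i$ be its time.
The ends of every other link of the walk are at $d_{i-1}$-distance zero, and the ends of every arc are at $d_{i-1}$-distance at most one.
Hence $d_{i-1}(u,x)+d_{i-1}(x',v)\le\ell$.
By the triangle inequality,
$$
r/2\le d_{i-1}(u,v)\le\ell+d_{i-1}(x,x')\le\ell+d(x,x')\:.\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:far}
If two different nice $T$-walks end at the same position and start at $x$ and $x'$ respectively, then $d(x,x')\ge r/4$.
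\end{lemma}

\begin{proof}
The union $U$ of the two walks is connected and has at most $2T=r/4$ arcs.
By Lemma~\ref{lem:trail}, no cycle of $U$ contains a link.
A cycle without links is a whole tour and has at least $r$ arcs.
So $U$ is a tree.
Consecutive edges of a nice walk are distinct, and hence both walks are paths in $U$.

Remove their longest common final segment.
What remains are two paths $Q$ and $Q'$ that end at a common position $z$ and together form the path from $x$ to $x'$ in $U$.
They have the same number of arcs, and they are not both of length zero.
If one has length zero, then the other consists of links.
Otherwise their last edges are different.
Only one arc enters $z$ forwards, so one of these last edges is a link.
In either case Lemma~\ref{lem:trail} applies to the path from $x$ to $x'$, and gives $d(x,x')\ge r/2-r/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
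Put $\rho=r/16$, $J=\lceil\log n\rceil$, and $R=DJ$.
Play $T$ rounds of the game on $Y$, starting with the number $V_x(\rho)$ at each position $x$.
Let $a_y$ be the final number at $y$.

For positive $a$ and $b$ we have
$$
\Bigl(a+\frac b2\Bigr)\Bigl(b+\frac a2\Bigr)=\frac54\,ab+\frac{a^2+b^2}2\ge\frac94\,ab\:.
$$
Thus every move at least doubles the product of all the numbers, while passing them along $\sigma$ leaves the product unchanged.
There are $mT$ moves, so
\begin{equation}\label{eq:low}
\prod_{y\in Y}a_y\;\ge\;2^{mT}\prod_{x\in Y}V_x(\rho)\:.
\end{equation}

On the other hand, a move along a link accounts for extending the walks that currently end at either of its ends across that link, at half their weight.
The shift by $\sigma$ accounts for appending a forward arc to every walk.
By induction on the number of these operations,
$$
a_y=\sum_Q2^{-\nu(Q)}\,V_{x(Q)}(\rho)\:,
$$
where $Q$ ranges over the nice $T$-walks ending at $y$, $x(Q)$ is the first position of $Q$, and $\nu(Q)$ is its number of links.

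Since $2\rho<r/4$, Lemma~\ref{lem:far} shows that the balls of radius $\rho$ around the positions $x(Q)$ are pairwise disjoint.
The walks with $\nu(Q)\ge J$ therefore contribute at most $2^{-J}n\le1$ to the sum.
If $\nu(Q)\le J-1$, then every point of the ball around $x(Q)$ is within distance
$$
\rho+T+D(J-1)\le R
$$
of $y$, so these walks contribute at most $V_y(R)$.
Hence $a_y\le V_y(R)+1\le2V_y(R)$.
Comparing with~\eqref{eq:low}, we get
$$
\frac{mr}8=mT\le\sum_{x\in Y}\log\frac{2V_x(R)}{V_x(\rho)}\:.
$$
The corresponding terms for $x\in X\setminus Y$ are positive, and the theorem follows.
\end{proof}

\subsection{The lower bound}

In the upper bound, the growth of balls at one scale is charged by about $\log\log k$ different scales.
We now show that this can really happen.
We take a cycle and add about $\frac12\log\log k$ levels of random chords, each level having weight of order $\log k$ times that of the cycle.
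Chords that can be bypassed are then removed, following the deletion method of Erd\H{o}s~\cite{Erdos}.
Instances based on graphs of large girth were used for the greedy algorithm in~\cite{CRV}; the extra factor here comes from superimposing many levels.

Let $k$ be large, and put
$$
h=\Bigl\lfloor\frac{\log k}2\Bigr\rfloor\:,\qquad N=4^h\:,\qquad L=\Bigl\lfloor\frac{\log h}2\Bigr\rfloor\:,
$$
so that $N\le k$ and $2^L\le\sqrt h$.
For $1\le j\le L$, let
$$
\lambda_j=2^{j-L}\:,\qquad w_j=h/\lambda_j\:,\qquad M_j=\lambda_jN/64\:.
$$
Each $M_j$ is an integer.
Start with a cycle on $\mathbb Z_N$ whose edges have weight one.
For each $j$, add $M_j$ \emph{chords of level $j$}, each of weight $w_j$.
All ends of all chords are chosen independently and uniformly from $\mathbb Z_N$.

The \emph{$j$-cost} of a path is its weight when all chords of level at most $j$ are counted as free.
A chord of level $j$ is \emph{bad} if its ends are joined by a path that avoids it and has $j$-cost at most $w_j$.
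Otherwise it is \emph{good}.
Loops and chords parallel to another edge are bad, so the cycle and the good chords form a simple graph.

\begin{lemma}\label{lem:bad}
Each chord is bad with probability at most $6\sqrt h\,\exp(h)/N$.
\end{lemma}

\begin{proof}
Fix a chord $e$ of level $j$, condition on its first end $s$, and put $\lambda=\lambda_j$.
Let $Z$ be the number of vertices that can be reached from $s$ by a path that avoids $e$ and has $j$-cost at most $w_j$.
The second end of $e$ is uniform and independent of this set of vertices, so $e$ is bad with probability $\mathbb E[Z]/N$.
Since $\lambda w_j=h$,
$$
Z\le\exp(h)\sum_P\exp\bigl(-\lambda\,\mathrm{cost}_j(P)\bigr)\:,
$$
where $P$ ranges over all paths that start at $s$ and avoid $e$.

A path with $p$ chords is described by a sequence of $p$ distinct chords, a direction for each of them, and $p+1$ integers giving the signed lengths of its stretches along the cycle.
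For a given description to be realised, the end at which each chord is entered must be a vertex determined by $s$, the integers, and the preceding chords.
This has probability $N^{-p}$.
Hence
$$
\mathbb E[Z]\le\exp(h)\sum_{p\ge0}\alpha^{p+1}\beta^p\:,
$$
where
$$
\alpha=\sum_{z\in\mathbb Z}\exp(-\lambda|z|)\le1+\frac2\lambda\le\frac3\lambda
$$
and
$$
\beta=\sum_{i\le j}\frac{2M_i}N+\sum_{i>j}\frac{2M_i}N\exp(-\lambda w_i)\:.
$$
We have $2M_i/N=2^{i-j}\lambda/32$ for every $i$, and $\lambda w_i=2^{j-i}h\ge\sqrt h$.
Therefore
$$
\beta\le\frac\lambda{32}\Bigl(2+2\sqrt h\,\exp(-\sqrt h)\Bigr)\le\frac{3\lambda}{32}\:.
$$
Thus $\alpha\beta<1/2$, and $\mathbb E[Z]\le2\alpha\exp(h)\le6\sqrt h\,\exp(h)$.
\end{proof}

\begin{proof}[Proof of the lower bound of Theorem~\ref{thm:main}]
As $N=4^h$, the probability in Lemma~\ref{lem:bad} tends to zero.
The chords of each level have total weight $M_jw_j=hN/64$.
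So there is an outcome in which the good chords have total weight at least $(1-o(1))LhN/64$.
Fix such an outcome, and let $G$ consist of the cycle and the good chords.

Request the two ends of each good chord, in nondecreasing order of level.
This makes at most $\sum_jM_j\le N/32\le k$ requests.
Repeat the last one, at no cost, until there are exactly $k$.

We claim that the algorithm serves each new request by buying just its chord.
Suppose that this has held so far, and let the next chord $e$ have level $j$.
Only chords of level at most $j$ have been bought, so the current cost of any path is at least its $j$-cost.
Since $e$ is good, every other path between its ends costs more than $w_j$.
The algorithm therefore buys $e$, which proves the claim.

The cycle connects all the requests, so $\opt\le N$.
It follows that
$$
f(k)\ge(1-o(1))\frac{Lh}{64}=\Bigl(\frac1{256}-o(1)\Bigr)\log k\log\log k\:.\qedhere
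$$
\end{proof}

\section{Concluding Remarks}

We have shown that $f(k)=\Theta(\log k\log\log k)$.
We made no attempt to optimise the constants.
Does $f(k)/(\log k\log\log k)$ converge, and if so, to what?

Chen, Roughgarden, and Valiant~\cite{CRV} study the cost-sharing protocol in which the players are ordered and each edge is paid for by the first player whose path uses it.
Each player then minimises the weight of the edges not used by earlier players, so the pure equilibria are exactly the runs of the greedy algorithm.
By Theorem~\ref{thm:main}, the worst-case price of anarchy of this protocol in undirected networks with $k$ players is $\Theta(\log k\log\log k)$.

Bamas, Drygala, and Maggiori~\cite{BDM} also consider variants of the algorithm in which a chosen path does not become free, and shortcuts of weight zero are instead added between certain terminals on it.
Our lower bound applies to these variants, because every path it makes the algorithm buy is a single edge.
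We do not claim the upper bound for them, since Lemma~\ref{lem:links} uses the fact that the whole path becomes free.
It would be of interest to determine their competitive ratios too.

\end{document}
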